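# Recognizing the face numbers of polytopes is hard in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nevo asked whether the f-vectors, or the flag vectors, of convex polytopes of a fixed dimension $d$ can be recognized in polynomial time. He conjectured that the f-vector problem is NP-hard. We prove this conjecture for every odd $d\ge9$, as a consequence of a Diophantine universality theorem for f-vectors. For flag vectors we answer the question negatively and unconditionally for every $d\ge 9$: the problem is not in NP, and requires exponential time.

## 1. Introduction

The f-vectors of 3-polytopes are described by Steinitz's inequalities, and those of simplicial polytopes by the g-theorem of Billera–Lee and Stanley. Both descriptions can be tested in time polynomial in the bit length $N$ of the vector; for the second, see [N1, Theorem 1.4].

For general polytopes of a fixed dimension $d\ge4$, Nevo asked whether a polynomial-time test exists [N1, Problem 1.5]. He asked the same for flag vectors, and later conjectured that the f-vector problem is NP-hard [N2, Section 5].

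To my knowledge, the best previous results are the following.

- Recognition is possible in doubly exponential time [N1].
- When $d$ is part of the input and only a few face numbers are constrained, related problems are at least as hard as testing for semiprimes, or for a divisor in a given interval [N2].
- For $d\ge6$, the f-vectors do not form a semi-algebraic set of lattice points [SZ]. This also holds for simplicial polytopes, so it does not imply hardness.
- Realizability of a *given face lattice* is NP-hard for $d=4$ [RZ]. This does not transfer directly to face numbers, since many lattices share them.

No hardness result for recognizing f-vectors or flag vectors appears to have been known in any fixed dimension.

Call a finite Eulerian lattice of rank $d+1$ a **$d$-lattice**. Call it **connected** if the proper part of every interval of length at least 3 is connected. The face lattices of $d$-polytopes, and of regular CW $(d-1)$-spheres with the intersection property, are connected $d$-lattices. The flag vector lists the numbers $f_S$ of chains of faces whose set of dimensions is $S$.

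**Theorem 1 (universality).** Let $d\ge9$ be odd. From $Q\in\mathbb Z[u_1,\dots,u_r,y_1,\dots,y_m]$ one can compute a polynomial map $\varphi\in\mathbb Q[u_1,\dots,u_r,t]^d$ such that the following are equivalent for all integers $t\ge1$ and all $u\in\{0,\dots,t\}^r$:

1. $Q(u,y)=0$ for some $y\in\{0,\dots,t\}^m$;
2. $\varphi(u,t)$ is the f-vector of a rational $d$-polytope;
3. $\varphi(u,t)$ is the f-vector of a $d$-lattice.

**Corollary 2.** Fix an odd $d\ge9$.

(a) Recognizing the f-vectors of $d$-polytopes is NP-hard.

(b) It is undecidable whether a given curve $\varphi\in\mathbb Q[t]^d$ passes through the f-vector of a $d$-polytope at some positive integer $t$.

Both statements hold for every class of $d$-lattices that contains the rational $d$-polytopes.

**Theorem 3.** Fix any $d\ge9$. There is an $\varepsilon>0$ such that the flag vectors of $d$-polytopes cannot be recognized in nondeterministic time $O(2^{\varepsilon N})$. In particular, the problem is in neither P nor NP. The same holds for every class of connected $d$-lattices that contains the rational $d$-polytopes.

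We do not settle the f-vector conjecture for even $d$ or for $d=5,7$, nor the flag vector question for $4\le d\le8$.

**Method.** Our method resembles the approach of Brinkmann and Ziegler [BZ] to small 4-polytopes, and uses their model of connected Eulerian lattices. They treat the facets as the unknowns of an integer program, constrained by the f-vector and the Euler relations of intervals. Infeasibility excludes all Eulerian lattices at once, and geometric realization is a separate step.

For neighborly f-vectors in odd dimension, we reduce such constraints to power-sum equations in the facet sizes, and we realize every solution by a polytope (Section 2). Four power sums then suffice to encode arbitrary Diophantine equations (Sections 3 and 4). Flag vectors also constrain how the facets fit together, which lets us encode tilings (Sections 5 and 6).

## 2. Neighborly lattices and power sums

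The elements of a $d$-lattice are its *faces*, with dimension equal to rank minus one. Let $|H|$ be the number of vertices of a face $H$, and define its **excess** by $x(H)=|H|-\dim H-1$.

Intervals of length two have four elements. By induction, every face is therefore a join of vertices and a meet of facets. We identify faces with their vertex sets.

Choosing a new vertex at each step of a maximal chain shows that a face of rank $r$ is the join of $r$ distinct vertices. Thus $x(H)\ge0$. If $x(H)=0$, then each facet of $H$ omits exactly one vertex, and each vertex is omitted by some facet. Taking intersections shows that $H$ is a simplex.

The next lemma is classical for polytopes [G, Chapter 7].

**Lemma 4.** Suppose a $d$-lattice has $f_{j-1}=\binom nj$ for $1\le j\le k$. Then it is *$k$-neighborly*: every set of at most $k$ vertices is a simplex face. Moreover, all faces of rank at most $2k$ are simplices.

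*Proof.* For $j\le k$, send each $j$-set of vertices to its join. The image contains all $\binom nj$ faces of rank $j$, so the map is a bijection onto them. A face of rank $j$ with more than $j$ vertices would be the join of each of its $j$-subsets, contradicting injectivity. This proves the first claim.

Suppose $H$ is a minimal non-simplex face, of rank $D+1\le2k$. Then $D\ge k$ and $m=|H|\ge D+2$. Its boundary is a $k$-neighborly Eulerian simplicial complex, so $h_i=\binom{m-D+i-1}{i}$ for $0\le i\le k$. These numbers strictly increase. But the Dehn–Sommerville equations [S, Section 3.16] give $h_k=h_{D-k}$, and $0\le D-k<k$. ∎

Now let $d=2k+1$. Given $n$ and $p=(p_1,\dots,p_k)$, define $\Phi(n,p)=(F_1,\dots,F_d)$ by $F_r=\binom nr$ for $0\le r\le k$ and
$$\sum_{r=0}^d(-1)^r(r-d)^jF_r+(n-d)^j=p_j\qquad(0\le j\le k),\tag{1}$$
where $p_0=0$ and $0^0=1$. This is a Vandermonde system for $F_{k+1},\dots,F_d$. Hence $\Phi$ is a polynomial map with rational coefficients.

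Call $p$ **representable** if there is a finite multiset of positive integers $x_i$ with $\sum_i x_i^j=p_j$ for $1\le j\le k$.

**Proposition 5.** If $\Phi(n,p)$ is the f-vector of a $d$-lattice, then $p$ is representable. If $p$ is representable and $n=(d+1)(p_1+1)$, then $\Phi(n,p)$ is the f-vector of a rational $d$-polytope.

*Proof.* Consider any $k$-neighborly $d$-lattice with $n$ vertices. For $0\le j\le k$, add the Euler relations of the intervals above all $j$-sets of vertices. This gives
$$\sum_H(-1)^{\operatorname{rank}H}\binom{|H|}{j}=0.$$
By linearity, the same holds with $(|H|-d)^j$ in place of the binomial coefficient. By Lemma 4, all faces below the facets are simplices. So the face numbers satisfy (1) with
$$p_j=\sum_{H\text{ facet}}x(H)^j\qquad(1\le j\le k).$$
This proves the first claim. For the second, it suffices to construct a $k$-neighborly polytope with $n$ vertices whose non-simplex facets have exactly the excesses $x_i$.

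Split $\{1,\dots,n\}$ into consecutive intervals $I_1,I_2,\dots$. Take one interval of size $d+x_i$ for each $i$, and let the others be singletons. There are at least $d+1$ singletons.

Choose polynomials $q_i$ of degree at most $2k$ such that $q_i(\xi)>q_j(\xi)$ whenever $\xi\in I_i$ and $j\ne i$. These conditions are open, and the pieces of a suitable convex piecewise linear function satisfy them. Put $h(\xi)=q_i(\xi)$ for $\xi\in I_i$, and
$$P=\operatorname{conv}\{(\xi,\xi^2,\dots,\xi^{2k},h(\xi)):\xi=1,\dots,n\}.$$
The polynomials $\prod_{\eta\in S}(\xi-\eta)^2$ with $|S|\le k$ show that $P$ is $k$-neighborly with $n$ vertices.

A set $S$ of $d+1$ vertices is affinely dependent exactly when
$$\sum_{\xi\in S}h(\xi)\prod_{\eta\in S\setminus\{\xi\}}(\xi-\eta)^{-1}=0.$$
If $S$ is not contained in one interval, then it meets some $I_i$ in between $1$ and $2k+1$ points. The values of $q_i$ at these points can be varied independently. So the displayed expression is a nonzero linear form in the coefficients of the $q_i$.

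Choose rational coefficients at which none of these finitely many forms vanishes. Then $P$ is $d$-dimensional, and the vertex set of each non-simplex facet lies in one interval. Conversely, an interval $I_i$ of size $d+x_i$ is the vertex set of the facet defined by $h\ge q_i$. ∎

## 3. Packing binary labels into power sums

Fix $k\ge4$. A **signed configuration** is a finitely supported function $\Lambda:\{0,1\}^s\times\mathbb Z\to\mathbb Z$. Write the coordinates as $(a_1,\dots,a_s,b)$, and put $\Lambda(q)=\sum_z\Lambda(z)q(z)$ for a polynomial $q$.

Call $\Lambda$ **feasible** if some nonnegative configuration $\mu$, that is, a finite multiset, satisfies $\mu(q)=\Lambda(q)$ whenever $\deg q\le k$.

**Lemma 6.** Let $B\ge1$ be an integer with $|\Lambda(q)|\le B$ for all monomials $q$ of degree at most $k$. Put $L=(12B)^{k+1}$.

(a) If $s\ge1$, then $\Lambda$ is feasible if and only if its push-forward under
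$$\pi(a_1,\dots,a_s,b)=(a_1,\dots,a_{s-1},La_s+b)$$
is feasible.

(b) If $s=0$, then $\Lambda$ is feasible if and only if the vector with entries $p_j=\Lambda((L+b)^j)$ is representable.

*Proof.* We use the following fact: an integer polynomial that vanishes at $L$, and whose coefficients are less than $L$ in absolute value, is zero.

(a) The map $\pi$ is affine, so it preserves feasibility. Conversely, let $\mu'$ witness feasibility of $\pi_*\Lambda$, and call its last coordinate $y$. Since $a_s\in\{0,1\}$ and $k\ge4$,
$$\mu'\big(y^2(y-L)^2\big)=\Lambda\big(b^4+2L(2a_s-1)b^3+L^2b^2\big)\le8BL^2.$$
One of $|y|$ and $|y-L|$ is at least $L/2$. So at each point of $\mu'$, the other is at most $\sqrt{32B}\le6B$. Hence $\mu'=\pi_*\mu$ for a multiset $\mu$ of $\Lambda(1)\le B$ points, all with $|b|\le6B$.

For a monomial $q$ in $a_1,\dots,a_{s-1}$ and $j\le k-\deg q$, we have
$$0=(\mu-\Lambda)\big(q\,(La_s+b)^j\big)=\sum_i\binom ji(\mu-\Lambda)(q\,a_s^ib^{j-i})\,L^i.$$
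Each coefficient has absolute value at most $2^k(B(6B)^k+B)<L$, so each vanishes. Thus $\mu$ witnesses feasibility of $\Lambda$.

(b) If $\mu$ witnesses feasibility, then its points satisfy $b^2\le B$. The positive integers $L+b$ therefore represent $p$.

Conversely, let the $x_i$ represent $p$. Then
$$\sum_i x_i(x_i-L)^2=\Lambda((L+b)b^2)\le2BL.$$
A term with $x_i\le L/2$ would be at least $L^2/4>2BL$. Hence every $x_i$ exceeds $L/2$, and so $|x_i-L|\le2B$. The number of terms is at most $2p_1/L\le4B$.

Let $\mu$ be the multiset of the numbers $x_i-L$. Expand $(\mu-\Lambda)((L+b)^k)=0$ in powers of $L$. The coefficients are at most $2^k(4B(2B)^k+B)<L$ in absolute value, so they vanish. ∎

## 4. Encoding Diophantine equations

A **simple system** is a finite system in integer unknowns $z_v$, in which each equation $E$ has one of the forms
$$\sum_{v\in T_E}z_v=c_E\quad\text{(linear)},\qquad\sum_{v\in T_E}z_v^2=c_E\quad\text{(quadratic)}.$$
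Throughout this section, $t\ge1$ and $u\in\{0,\dots,t\}^r$.

**Lemma 7.** From $Q$ one can compute a simple system with $c_E\in\mathbb Z[u,t]$, and a polynomial $W$, with the following properties. The system is solvable if and only if condition 1 of Theorem 1 holds. In that case it has a solution with all $|z_v|\le W(t)$.

*Proof.* Linear equations provide the constants, the parameters $u_i$, negatives, copies and sums. Below, $\Sigma$ denotes a sum of squares of four new unknowns. By Lagrange's theorem, it can take any nonnegative integer value.

The condition $0\le y\le t$ is expressed by
$$y+y'=t,\qquad y^2+y'^2+\Sigma=t^2.$$
For squaring, use the following equations, with the same $\Sigma$ in both places:
$$z+z'=0,\quad w+w'=-1,\quad w'^2+\Sigma=C+1,\quad w^2+z^2+z'^2+\Sigma=C.$$
They imply $w=z^2$. Conversely, they are solvable when $w=z^2$ and $C\ge w^2+2z^2$. Products are obtained from $2yz=(y+z)^2-y^2-z^2$.

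Evaluate $Q$ with these operations, and set the output equal to zero. For inputs in $[0,t]$, all intermediate values are bounded by a computable polynomial in $t$. This gives suitable polynomials $C(t)$ and $W(t)$. ∎

**Lemma 8.** From such a system one can compute a signed configuration $\Lambda$, supported on a fixed finite set and with weights in $\mathbb Z[u,t]$, that is feasible if and only if the system is solvable.

*Proof.* **Sites and labels.** Give each unknown $z_v$ a *square* of four *sites* $(v,i,j)$, where $i,j\in\{0,1\}$. The two rows and two columns of a square are its *lines*. We introduce labels carried by sites, and distinguished sets of labels called *blocks*.

- For each $v$, take a set $\beta_v$ of $k-2$ new labels, carried by the four sites of $v$. For each line $\lambda$ of its square, take a new label, also written $\lambda$, carried by the two sites of that line. Each $\beta_v\cup\{\lambda\}$ is a block.
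- For each linear equation $E$, take a block $\alpha_E$ of $k-1$ new labels. One of them is carried by row 0 of every $v\in T_E$. The others are carried by column 0 of every $v\in T_E$.
- For each quadratic equation $E$, take a block $\alpha_E$ of $k-2$ new labels, carried by all sites of every $v\in T_E$.

By construction:

(∗) Within a square, each label is carried by no site, by one line, or by all four sites.

Let $s$ be the number of labels, and identify sets of labels with points of $\{0,1\}^s$. Let $A(\omega)$ be the label set of a site $\omega$. Let $K$ be the family of label sets that contain no block. It is closed under taking subsets.

Write $a^\alpha=\prod_{i\in\alpha}a_i$. Call a monomial $a^\alpha b^j$ **essential** if $\alpha\notin K$ and $|\alpha|+j\le k$. Essential monomials vanish on $K\times\mathbb Z$. Those with $j\ge1$ are exactly:

- $a^\alpha b$, for a block $\alpha$ of size $k-1$;
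- $a^{\alpha_E}b$, $a^{\alpha_E}a_ib$ and $a^{\alpha_E}b^2$, for a quadratic equation $E$ and $i\notin\alpha_E$.

**The configuration.** Write $[A,b]$ for the unit mass at $(A,b)$. Put
$$\Lambda_0=\sum_\omega[A(\omega),0]+\sum_{E\text{ linear}}c_E\big([\alpha_E,1]-[\alpha_E,0]\big)+\sum_{E\text{ quadratic}}2c_E\big([\alpha_E,1]+[\alpha_E,-1]-2[\alpha_E,0]\big),$$
$$\Lambda=\Lambda_0+R(t)\sum_{A\in K}\sum_{b=0}^k[A,b],$$
where the polynomial $R$ is chosen below. On essential monomials, both $\Lambda_0$ and $\Lambda$ take these values:

- on $a^\alpha$, the number of sites carrying all of $\alpha$;
- on $a^{\alpha_E}b$ with $E$ linear, the value $c_E$;
- on $a^{\alpha_E}b^2$ with $E$ quadratic, the value $4c_E$;
- on all others, zero.

**Feasibility gives a solution.** Let $\mu$ witness feasibility. If a site $\omega$ of $v$ lies on the lines $\lambda$ and $\lambda'$, then it is the only site carrying the $k$-set $\beta_v\cup\{\lambda,\lambda'\}$. So exactly one point $P_\omega$ of $\mu$ carries this set.

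Take any label $i$. By (∗), one of the lines through $\omega$, say $\lambda$, has both or neither of its sites carrying $i$. Exactly two points of $\mu$ carry $\beta_v\cup\{\lambda\}$. The value on $a^{\beta_v\cup\{\lambda,i\}}$ shows that, correspondingly, both or neither of them carries $i$. Hence $P_\omega$ has label set exactly $A(\omega)$. In particular, the points $P_\omega$ are distinct. The values on $a^\alpha$ for blocks $\alpha$ now show that no other point of $\mu$ carries a block.

The equations $\mu(a^{\beta_v\cup\{\lambda\}}b)=0$ say that the $b$-coordinates sum to zero along each line. So $P_{(v,i,j)}$ has $b=(-1)^{i+j}z_v$ for an integer $z_v$. The values on $a^{\alpha_E}b$ for linear $E$, and on $a^{\alpha_E}b^2$ for quadratic $E$, say that $z$ solves the system.

**A solution gives feasibility.** Let $z$ be a solution with $|z_v|\le W(t)$, and put
$$\mu_z=\sum_{v,i,j}[A(v,i,j),(-1)^{i+j}z_v].$$
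It takes the listed values on all essential monomials. For $a^{\alpha_E}a_ib$ this follows from (∗), because the signs cancel along every line. Thus $\nu=\Lambda_0-\mu_z$ vanishes on all essential monomials.

There is a unique signed configuration $\nu'$ supported on $K\times\{0,\dots,k\}$ that agrees with $\nu$ on all $a^\alpha\binom bj$ with $\alpha\in K$ and $0\le j\le k$. Indeed, the evaluation matrix of these functions on $K\times\{0,\dots,k\}$ is integral and unitriangular. On essential monomials, $\nu'$ and $\nu$ both vanish. Since $a_i^2=a_i$, they agree on all polynomials of degree at most $k$.

The weights of $\nu'$ are fixed polynomials in $z$ and the $c_E$. Choose $R\in\mathbb Z[t]$ to bound their absolute values for all $|z_v|\le W(t)$ and all allowed $u$. Then
$$\mu_z+\nu'+R(t)\sum_{A\in K}\sum_{b=0}^k[A,b]$$
is nonnegative and witnesses feasibility. ∎

**Proof of Theorem 1.** Put $k=(d-1)/2\ge4$, and take $\Lambda$ from Lemmas 7 and 8. Apply Lemma 6(a) $s$ times, and then Lemma 6(b). At each stage, the values on monomials lie in $\mathbb Z[u,t]$. So $B$, and hence $L$, can be chosen as a computable integer polynomial in $t$.

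We obtain $p\in\mathbb Z[u,t]^k$ that is representable exactly when condition 1 holds. Put
$$\varphi=\Phi\big((d+1)(p_1+1),\,p\big).$$
Proposition 5 gives $1\Rightarrow2$ and $3\Rightarrow1$, and $2\Rightarrow3$ is immediate. ∎

**Proof of Corollary 2.** (a) Manders and Adleman [MA] proved that it is NP-complete to decide, for positive integers $u_1,u_2,u_3$ in binary, whether $u_1y_1^2+u_2y_2=u_3$ has a solution in nonnegative integers. Apply Theorem 1 to this one polynomial, and evaluate the resulting fixed map $\varphi$ at $t=u_1+u_2+u_3$. If the value is not a vector of positive integers, replace it by a fixed no-instance. This is a polynomial-time many-one reduction.

(b) Take $r=0$. Then some $\varphi(t)$ is an f-vector if and only if $Q$ has a zero in nonnegative integers. This is undecidable [M]. ∎

## 5. Flag vectors count coloured faces

The next lemma lets three power sums force many different face sizes.

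**Lemma 9.** Let $B\ge1$, $0\le m\le B$ and $L\ge(10B)^3$ be integers. Let $X$ and $Y$ be multisets of positive integers with $\sum_Yy^3\le B$. Suppose that
$$\sum_Xx^j=mL^j+\sum_Yy^j\qquad(j=1,2,3).$$
Then $X$ consists of $m$ copies of $L$ and a multiset with the same first three power sums as $Y$.

*Proof.* We have $\sum_Xx(x-L)^2=\sum_Yy(y-L)^2\le BL^2$. So the elements $x\le L/2$ have sum at most $4B$. Put
$$\delta_j=\sum_Yy^j-\sum_{x\le L/2}x^j,\qquad\text{so that}\quad|\delta_j|\le(4B)^j.$$
Write the other $m'$ elements as $L+b$, and put $b_j=\sum b^j$. Then $m'\le4B$ and $b_2\le2BL$, so $|b_1|\le3B\sqrt L$.

The equation $(m'-m)L+b_1=\delta_1$ forces $m'=m$. The three equations now give
$$b_1=\delta_1,\qquad b_2=\delta_2-2L\delta_1,\qquad b_3=\delta_3-3L\delta_2+3L^2\delta_1.$$
We have $|b_3|\le b_2^{3/2}<L^2$, $|\delta_3|<L^2$ and $3L|\delta_2|<L^2$. Hence $\delta_1=0$.

It follows that $b_2\le16B^2$, so $3L|\delta_2|\le128B^3$ and $\delta_2=0$. Thus every $b$ is zero, and $\delta_3=0$. ∎

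Fix $d\ge9$, and put $e=d-3$. In a connected $d$-lattice, call an $e$-face **special** if it is not a simplex. The interval above an $e$-face $G$ is the face lattice of a polygon. So $G$ lies in equally many ridges (faces of dimension $e+1$) and facets. Call this number $\deg G$; it is at least 3.

In a 3-neighborly lattice, for $j\le3$ and $i\ge e$,
$$f_{\{j-1,i\}}=\sum_{\dim H=i}\binom{|H|}j,\qquad f_{\{j-1,e,e+1\}}=\sum_{\dim G=e}\deg G\binom{|G|}j,$$
where the index $-1$ is omitted when $j=0$. Hence all the sums in the next definition can be computed from the flag vector.

Fix a set of colours $\{1,\dots,c\}$. For a positive integer $M$, put
$$Z=2(4ec^2M^2)^3+1,\qquad L_\gamma=Z^{16^\gamma}.$$
A **certificate** for a proposed flag vector consists of $M$ and integers $V_\gamma,D_\gamma\in[0,M]$, one pair for each colour, satisfying the following conditions.

- **(C1)** $f_1=\binom{f_0}2$, $f_2=\binom{f_0}3$ and $f_{\{0,e-1\}}=ef_{e-1}$.
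- **(C2)** For $j=1,2,3$, with $G$ ranging over the $e$-faces,
$$\sum_Gx(G)^j=\sum_\gamma V_\gamma L_\gamma^j,\qquad\sum_G\deg G\cdot x(G)^j=\sum_\gamma D_\gamma L_\gamma^j.$$
- **(C3)** $\sum_Hx(H)\le\sum_\gamma D_\gamma L_\gamma+M$, both when $H$ ranges over the ridges and when it ranges over the facets.

**Lemma 10.** Suppose the flag vector of a connected $d$-lattice has a certificate.

(a) Every special face has excess $L_\gamma$ for some $\gamma$, which we call its colour. There are $V_\gamma$ special faces of colour $\gamma$, and their degrees sum to $D_\gamma$.

(b) Let $\kappa_\gamma(H)$ count the special faces of colour $\gamma$ in $H$. For each monomial $q$ of degree 1, 2 or 3, the sums of $q(\kappa(H))$ over the ridges and over the facets can be computed in polynomial time from the flag vector and the certificate.

*Proof.* (a) By Lemma 4, the lattice is 3-neighborly. Apply Lemma 9 for $\gamma=c,c-1,\dots,1$, with $B=cML_{\gamma-1}^3$ and $L_0=Z$. This is allowed because $(10B)^3\le L_{\gamma-1}^{12}\le L_\gamma$. Do this first for the multiset of positive excesses $x(G)$. Then do it for the multiset in which each positive $x(G)$ is repeated $\deg G$ times.

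(b) Let $H$ range over the ridges, or over the facets. Put
$$s(H)=\sum_\gamma\kappa_\gamma(H),\qquad\eta(H)=x(H)-\sum_\gamma\kappa_\gamma(H)L_\gamma.$$
By (C1), all $(e-1)$-faces are simplices. So two special faces share at most $e$ vertices, and
$$|H|\ge\sum_\gamma\kappa_\gamma(H)(L_\gamma+e+1)-e\binom{s(H)}2.$$
This gives $\eta(H)\ge-e\,s(H)^2$ when $s(H)\ge1$. The same bound is trivial when $s(H)=0$.

By (a), $\sum_H\kappa_\gamma(H)=D_\gamma$, so $\sum_Hs(H)\le cM$. Condition (C3) gives $\sum_H\eta(H)\le M$. Therefore
$$\sum_H\big(s(H)+|\eta(H)|\big)\le cM+M+2ec^2M^2\le4ec^2M^2.$$
For $j=1,2,3$, it follows that the integer polynomial
$$\sum_H\Big(\eta(H)+\sum_\gamma\kappa_\gamma(H)X_\gamma\Big)^j$$
has all coefficients less than $Z/2$ in absolute value.

Its value at $X_\gamma=L_\gamma$ is the known number $\sum_Hx(H)^j$. Distinct monomials evaluate to distinct powers of $Z$. So its coefficients are the digits of this number in balanced base $Z$. The coefficients of degree $j$ are the required sums, multiplied by multinomial coefficients. ∎

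**Lemma 11.** Let $\Pi$ be a rational 3-polytope with coloured vertices. There is a rational $d$-polytope $P$ with these properties.

- Its flag vector has a certificate, and both have bit length $O(\log f_1(\Pi))$.
- Its special faces, and the ridges and facets containing a special face, correspond to the vertices, edges and facets of $\Pi$. The correspondence preserves incidences and colours.

*Proof.* Put $M=2(e+1)f_1(\Pi)$. For each vertex $v$ of colour $\gamma$, take $L_\gamma+e+1$ points
$$(v,\xi,\xi^2,\dots,\xi^e)\in\mathbb R^3\times\mathbb R^e.$$
Use distinct generic rational parameters $\xi$ throughout, and let $P$ be the convex hull. Since $e\ge6$, squares of polynomials of degree at most 3 show that all these points are vertices and that $P$ is 3-neighborly.

Let $S$ be a set of these points whose projection to $\mathbb R^3$ has affine rank $r$. We claim that, generically, $S$ has affine rank $\min(|S|,r+e)$. The upper bound is clear. For the lower bound, start with $r$ points whose projections are independent, and add the others one at a time. While the span has rank less than $r+e$, it contains no whole fibre of the projection. It then meets the moment curve in each fibre in finitely many points, so the next parameter can be chosen to increase the rank.

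Consequently, the affine hull of a non-simplex face is a union of fibres. Such a face is therefore the preimage in $P$ of a face of $\Pi$. Conversely, the preimage of an $i$-face of $\Pi$ is a non-simplex face of dimension $e+i$. This proves the correspondence and (C1).

Let $V_\gamma$ and $D_\gamma$ be the number and the total degree of the vertices of $\Pi$ of colour $\gamma$. Then (C2) holds. For ridges and for facets we have $\eta(H)\le(e+1)s(H)$ and $\sum_Hs(H)=2f_1(\Pi)$, which gives (C3).

Finally, $P$ has $M^{O(1)}$ vertices. Since $d$ is fixed, all its flag numbers are $M^{O(1)}$. ∎

## 6. Proof of Theorem 3

### Tilings

By the nondeterministic time hierarchy theorem [SFM], there is a set $\mathcal A$ of positive integers, written in binary, that lies in $\mathrm{NTIME}(2^N)$ but not in $\mathrm{NTIME}(2^{N/2})$.

We use the standard encoding of computations by tiles [vEB]. As in [GI], the tiles are fixed and the input is just the width. Take a nondeterministic machine that starts on a blank circular tape of $4w$ cells, measures the tape, and accepts exactly when $w\in\mathcal A$. With a large enough alphabet, it needs no further space and runs in time polynomial in $w$.

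Its computation tables give a finite tile set $T$, relations $\mathrm{Hor},\mathrm{Ver}\subseteq T^2$, disjoint sets of *first* and *last* tiles, and a first tile $t_0$ marking the initial head position. A **tiling** is a map $\{1,\dots,h\}\times\mathbb Z_{4w}\to T$ such that:

- consecutive tiles in a row satisfy $\mathrm{Hor}$, and consecutive tiles in a column satisfy $\mathrm{Ver}$;
- row 1 consists of first tiles and contains $t_0$ exactly once;
- row $h$ consists of last tiles.

A tiling exists if and only if $w\in\mathcal A$, and in that case there is one with $h$ polynomial in $w$. By marking the tiles of the first and last rows, we may assume that $\mathrm{Hor}$-related tiles agree on being first and on being last. We may also assume that $(t,t')\in\mathrm{Ver}$ implies that $t$ is not last and $t'$ is not first.

### Colours and tests

Use two *pole* colours, $\mathsf{top}$ and $\mathsf{bot}$, and the colours $(t,i,j,\pm)$ with $t\in T$ and $i,j\in\mathbb Z_4$. Call $(i,j,\pm)$ the *position* of such a colour, $i$ its *row*, and $j$ its *column*.

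The following unordered pairs of colours are **permitted**:

- $(t,i,j,-)$ and $(t,i,j,+)$;
- $(t,i,j,+)$ and $(t',i,j+1,-)$, if $(t,t')\in\mathrm{Hor}$;
- $(t,i,j,+)$ and $(t',i+1,j,-)$, if $(t,t')\in\mathrm{Ver}$;
- $\mathsf{top}$ and $(t,i,j,-)$, if $t$ is first;
- $(t,i,j,+)$ and $\mathsf{bot}$, if $t$ is last.

Two non-pole colours **clash** if they have the same position, or their rows differ by 2, or their columns differ by 2. In addition, $\mathsf{top}$ clashes with the non-pole colours whose tile is not first, and $\mathsf{bot}$ clashes with those whose tile is not last.

A vector is **$w$-good** if it has a certificate that passes the following tests.

- **(T1)** $V_{\mathsf{top}}=V_{\mathsf{bot}}=1$, $D_{\mathsf{top}}=4w$, $\sum_{i,j}V_{(t_0,i,j,-)}=1$, and $D_\gamma=3V_\gamma$ for every non-pole colour $\gamma$.
- **(T2)** The sum of $s(H)(s(H)-2)^2$ over the ridges is zero.
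- **(T3)** No ridge contains two special faces with a non-permitted pair of colours. No facet contains two special faces with clashing colours.

Test (T3) is the vanishing of certain sums of $\kappa_\gamma\kappa_{\gamma'}$ or of $\kappa_\gamma(\kappa_\gamma-1)$. We evaluate (T2) and (T3) by the digit extraction in Lemma 10. Thus the tests are defined for every proposed vector and certificate, and they take polynomial time.

### A tiling gives a good flag vector

Given a tiling, form a graph with two poles and the vertices $(i,j,\pm)$, where $1\le i\le h$ and $j\in\mathbb Z_{4w}$. Join $(i,j,+)$ to $(i,j,-)$, to $(i,j+1,-)$, and, if $i<h$, to $(i+1,j,-)$. Join the top pole to every $(1,j,-)$, and the bottom pole to every $(h,j,+)$. Colour each non-pole vertex by its tile and its position modulo 4.

This is a honeycomb on a cylinder, closed up by the two poles. Its faces are the hexagons
$$(i,j,+),\ (i,j+1,-),\ (i,j+1,+),\ (i+1,j+1,-),\ (i+1,j,+),\ (i+1,j,-)$$
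and the quadrilaterals at the poles. Any two faces are disjoint or meet in a vertex or an edge. By Steinitz's theorem, this is the boundary of a rational 3-polytope.

All its edges are permitted, and no face contains a clash. So for $w\in\mathcal A$, Lemma 11 gives a rational $d$-polytope with a $w$-good flag vector. The vector and its certificate have at most $C\log_2(2w)$ bits, for a constant $C$.

### A good flag vector gives a tiling

Suppose a connected $d$-lattice has a $w$-good flag vector. By (T2), every ridge contains zero or two special faces. Form a graph whose vertices are the special faces and whose edges are the ridges containing two of them. The graph is simple, because such a ridge is the join of its two special faces. A facet containing a vertex of this graph contains exactly two edges at that vertex.

**Step 1: cells.** All degrees are at least 3, so (T1) makes every non-pole degree exactly 3. Any two edges at such a vertex therefore lie in a common facet. By (T3), its non-pole neighbours have distinct positions.

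The permitted pairs now leave only one possibility. A vertex of sign $-$ has a *middle* neighbour in the same row and column, a *west* neighbour in the previous column, and a *north* neighbour. The north neighbour is the top pole if the tile is first, and otherwise lies in the previous row. Likewise, a vertex of sign $+$ has a middle, an *east* and a *south* neighbour.

The middle edges pair the non-pole vertices into *cells* $u=(u^-,u^+)$, each carrying a tile. Moving east defines a permutation $\rho$ of the cells, which preserves being first and being last. Moving south defines an injection $\sigma$ from the non-last cells to the non-first cells.

**Step 2: $\rho$ and $\sigma$ commute.** Let $u$ be a non-last cell in row $i$ and column $j$. Let $F$ be the facet containing the east and south edges of $u^+$. It contains $(\rho u)^-$ and $(\sigma u)^-$.

At $(\rho u)^-$, the facet cannot continue north, because that neighbour clashes with $(\sigma u)^-$. So it continues to $(\rho u)^+$. From there it cannot continue east, because column $j+2$ clashes with $u^+$. Hence $F$ contains $(\sigma\rho u)^-$.

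At $(\sigma u)^-$, the facet cannot continue west, because that neighbour clashes with $(\rho u)^-$. So it continues to $(\sigma u)^+$. From there it cannot continue south, because both row $i+2$ and the bottom pole clash with $u^+$. Hence $F$ contains $(\rho\sigma u)^-$.

These two vertices of $F$ have the same position, so they coincide. Thus $\rho\sigma u=\sigma\rho u$.

**Step 3: the first row is one cycle.** Let $u$ be a first cell, and let $F$ be the facet containing the north and middle edges of $u^-$. It contains the top pole, so it cannot continue south from $u^+$. It therefore continues east to $(\rho u)^-$.

If it went on to $(\rho u)^+$, then both possible continuations would give a clash. So it returns north to the pole. Thus the edges from the top pole to $u^-$ and to $(\rho u)^-$ are consecutive in the polygon above that pole.

The cells $\rho u$ and $\rho^{-1}u$ lie in different columns, so they give the two neighbours of $u$ in this polygon. The polygon is connected and has length $D_{\mathsf{top}}=4w$. Hence the first cells form a single $\rho$-cycle of length $4w$.

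**Step 4: the tiling.** Fix a first cell $u$. The sequence $u,\sigma u,\sigma^2u,\dots$ cannot repeat, because $\sigma$ is injective and $u$ is not in its image. So it ends at a last cell $\sigma^{h-1}u$.

Assign to $(i,j)$ the tile of $\sigma^{i-1}\rho^ju=\rho^j\sigma^{i-1}u$. The permitted pairs give the relations $\mathrm{Hor}$ and $\mathrm{Ver}$, and (T1) gives exactly one $t_0$ in the first row. This is a tiling, so $w\in\mathcal A$.

### Conclusion

Suppose the flag vectors of the given class can be recognized in nondeterministic time $O(2^{\varepsilon N})$, where $\varepsilon=1/(4C)$. On input $w$, guess a vector and a certificate with at most $C\log_2(2w)$ bits. Check (C1)–(C3) and (T1)–(T3), and run the recognition algorithm on the vector.

By the two implications above, this procedure accepts exactly when $w\in\mathcal A$. It puts $\mathcal A$ in $\mathrm{NTIME}(2^{N/2})$, a contradiction. ∎

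For the class of all connected $d$-lattices, the bound is sharp up to the constant in the exponent. One can guess a lattice with the prescribed face numbers and check it in time $2^{O(N)}$.
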